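# Global regularity and scattering for the skew mean curvature flow of surfaces with small total curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth, asymptotically planar surface in $\mathbb R^4$ with small total curvature $\int|\mathrm{II}|^2d\mu$ has a global smooth skew mean curvature flow. For large times the surface is a graph, and the graph function scatters. The smallness condition is scale invariant, and the initial surface need not be a graph.

## 1. Introduction

The skew mean curvature flow of codimension-two immersions $F(t):\mathbb R^d\to\mathbb R^{d+2}$ is
$$\partial_tF=\mathbf J\mathbf H,\tag{1.1}$$
where $\mathbf H$ is the mean curvature vector and $\mathbf J$ is rotation by $\pi/2$ in the normal plane. For the graph of $u:\mathbb R^d\to\mathbb C$, the scale-invariant Sobolev space is $\dot H^{d/2+1}$. For the second fundamental form $\mathrm{II}$ it is $\dot H^{d/2-1}$.

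**Previous results.** Song [14] raised the problem of global existence under a small-energy assumption.

- Li [9] proved global existence and $H^2$ scattering, for $d\ge2$, for $H^\infty$ graphs that are small in $H^k\cap W^{2,q}$. Here $k>\max(\frac{d+7}2,d+1)$ and $q<2$. He removed the $W^{2,q}$ condition for $d\ge3$ in [10]. Huang, Li and Tataru [5] lowered the regularity for $d\ge4$.
- Global well-posedness for $\mathrm{II}$ small in the critical Besov space $\dot B^{d/2-1}_{2,1}$ is due to Lai, Shao, Zhang and Zhou [8] for $d\ge5$, and to Shao, Zhang and Zhou [13] for $d\ge3$.
- For $d=2$, the best result I know of follows from the work of Ifrim and Tataru [7] on conservative cubic quasilinear Schrödinger flows. It requires $u_0$ to be small in $H^s$ with $s>5/2$, which is more than half a derivative above scaling.

We treat the remaining dimension $d=2$ at the critical regularity, with the Sobolev norm in place of the stronger Besov norm. Let $\iota(x)=(x,0,0)$.

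**Theorem 1.** *There are absolute constants $\epsilon_0,C>0$ with the following property. Let $F_0:\mathbb R^2\to\mathbb R^4$ be an immersion with $F_0-\iota\in H^\infty$ and*
$$\epsilon^2:=\int|\mathrm{II}|^2\,d\mu\le\epsilon_0^2 .$$

*(a) The flow (1.1) has a unique global solution with $F(0)=F_0$ and $F-\iota\in C^\infty(\mathbb R;H^\infty)$.*

*(b) For all $t$, $\big|\int|\mathrm{II}(t)|^2d\mu-\epsilon^2\big|\le C\epsilon^4$. The function $t\mapsto\|\mathrm{II}(t)\|_{L^\infty}$ belongs to $L^4\cap L^\infty(\mathbb R)$.*

*(c) For large $|t|$ the surface is the graph of a function $u(t):\mathbb R^2\to\mathbb C$, and there are $u_\pm\in H^3$ such that*
$$\|u(t)-e^{it\Delta}u_\pm\|_{H^3}\to0\qquad(t\to\pm\infty).$$

**Corollary 2.** *Let $s>2$. If $u_0\in H^\infty(\mathbb R^2)$ and $\|u_0\|_{H^s}$ is sufficiently small, then the flow of its graph is a smooth graph for all time. It satisfies $\sup_t\|\nabla u(t)\|_{H^1\cap L^\infty}\lesssim_s\|u_0\|_{H^s}$ and scatters in $H^3$.*

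Theorem 1 applies to every $H^\infty$ graph with $\|\nabla u_0\|_\infty\le1$ and $\|\nabla^2u_0\|_2\le\epsilon_0/2$. In this class the scale-invariant quantity $\|u_0\|_{\dot H^1}\|u_0\|_{\dot H^{5/2}}^2$ is unbounded, so rescaling does not reduce the theorem to [7]. The exponent $2$ is the limit of a small-data theory, because any datum can be rescaled to be small in $H^s$ for $s<2$. As in [9], the data are smooth. We make no claim about continuous dependence in the critical topology.

**Method.** We use interaction Morawetz identities [2, 12] in the frequency-localized, translated form of Ifrim and Tataru [7], together with Tao's frequency envelopes. Related arguments appear in [3, 8, 13]. We work in conformal coordinates, which small total curvature controls, as in [4, 11].

Two further ingredients allow us to reach the critical norm. First, the Gauss curvature, the normal curvature and the time derivative of the metric are all div–curl forms in $\mathrm{II}$. Second, the conformal factor satisfies an exact double-divergence identity. Combined with a pointwise weighted Wente estimate, this identity controls the effect of the metric on a high-frequency wave with no logarithmic loss (Lemma 7).

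## 2. Preliminaries

Indices $a,b,c$ range over $\{1,2\}$ and are summed when repeated. We write $f^z(x)=f(x+z)$. The symbol $\star$ denotes a complex-bilinear expression with constant coefficients. The spatial $L^r$ norm is $\|\cdot\|_r$, and in $L^pL^r$ and $L^p\dot H^s$ the time norm comes first.

Let $P_k$ be standard Littlewood–Paley projections to $2^{k-1}\le|\xi|\le2^{k+1}$, $k\in\mathbb Z$, and write $f_k=P_kf$. Set
$$\chi_k(x)=2^{2k}\langle2^kx\rangle^{-10},\qquad \mathcal If=|x|^{-1}*f.$$
We have $\chi_j*\chi_k\lesssim\chi_{\min(j,k)}$, and $|x|^{-s}\approx\sum_l2^{(s-2)l}\chi_l$ for $0<s<2$. If a multiplier $m(D)$ has kernel $O(\chi_k)$, then $|m(D)f|^2\lesssim\chi_k*|f|^2$.

Let $\mathcal M$ be the algebra with norm $\|b\|_\infty+\|\nabla b\|_{L^{2,\infty}}$. This norm is invariant under translations and dilations.

**Lemma 3.** *(i) $\mathcal M$ acts boundedly by multiplication on $\dot H^{1/2}$ and $\dot H^{-1/2}$.*

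*(ii) If $\|b\|_\infty+\|\nabla b\|_2\le1$, then*
$$\|P_k(bf)\|_2\lesssim\sum_j2^{-|j-k|}\|f_j\|_2,\qquad \|P_k(bf)\|_4\lesssim\sum_j2^{-(j-k)_+}\|f_j\|_4 .$$

*(iii) If $b\in L^4$ and $\sup_j\|b_j\|_2\le1$, then $\|P_k(bf)\|_2\lesssim\sum_j2^{\min(j,k)}\|f_j\|_2$.*

*Proof.* If $|j-k|\ge3$, only the pieces $b_l$ with $l=\max(j,k)+O(1)$ contribute to $P_k(bf_j)$. Otherwise only $b_{\le k+5}$ contributes. Hölder's and Bernstein's inequalities give (ii) and (iii).

For (i), let $\|b\|_{\mathcal M}\le1$. The weak Young inequality gives $\|b_k\|_3\lesssim2^{-2k/3}$, and $\|f_j\|_6\lesssim2^{2j/3}\|f_j\|_2$. Hence $\|P_k(bf_j)\|_2\lesssim2^{-2(k-j)_+/3}\|f_j\|_2$. This proves the $\dot H^{1/2}$ bound, and duality gives the other. ∎

**Local theory.** Huang and Tataru [6, §1.4] prove existence and uniqueness of smooth solutions for large data with $\mathrm{II}\in H^k$, for any integer $k\ge7$. The lifespan depends only on this intrinsic norm and on bounds for the curvature and for $g,g^{-1}$. Solutions satisfy $\partial_tg=\mathrm{II}\star\mathrm{II}$, $\partial_td\mu=0$, and
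$$\frac d{dt}\int|\nabla^l\mathrm{II}|^2d\mu\le C_l\|\mathrm{II}\|_\infty^2\int|\nabla^l\mathrm{II}|^2d\mu;$$
see [15] and [9, Lemma 3.1]. On a finite time interval, a bound for $\|\mathrm{II}\|_\infty$ therefore controls $g^{\pm1}$ and all intrinsic Sobolev norms. Integration in time then controls the coordinate derivatives of $g$ and $F$.

Thus $F_0$ has a unique maximal solution with $F-\iota\in C^\infty([0,T_*);H^\infty)$, and
$$T_*<\infty\ \Longrightarrow\ \sup_{t<T_*}\|\mathrm{II}(t)\|_\infty=\infty.\tag{2.1}$$
Reflection in the last coordinate reverses time, so we consider only $t\ge0$. We may assume $\epsilon>0$.

## 3. The equations in conformal coordinates

### The gauge

Temporarily call the solution $\tilde F$, and let $\mathcal E=\{f\in L^4:\nabla f\in H^\infty\}$. The Beltrami coefficient $\mu_g$ of the metric lies in $C_t^\infty H^\infty$, and $\|\mu_g\|_\infty<1$. It equals $\bar\partial f$ plus quadratic terms, where $f$ is the horizontal part of $\tilde F-\iota$, viewed as a complex function.

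Let $\mathcal B$ be the Beurling transform. The operator $1-\mu_g\mathcal B$ is invertible on $L^2$ and, by differentiation, on every $H^m$. So $\theta=(1-\mu_g\mathcal B)^{-1}\mu_g$ satisfies $\theta-\bar\partial f\in C_t^\infty(L^1\cap H^\infty)$. The map
$$\Phi=x+f+\bar\partial^{-1}(\theta-\bar\partial f)\in x+C_t^\infty\mathcal E$$
solves $\bar\partial\Phi=\mu_g\partial\Phi$. It is proper of degree one, so it is a diffeomorphism by Stoilow factorization. From now on $F=\tilde F\circ\Phi^{-1}$. Then
$$g_{ab}=e^{2\phi}\delta_{ab},\qquad \partial_tF=\mathbf J\mathbf H+V_a\partial_aF,\qquad \gamma:=e^{-2\phi}.$$

At $t=0$, project and orthonormalize the constant normal frame $\nu^\infty$ outside a large disc. The obstruction to extending this frame is an integer, equal to $(2\pi)^{-1}$ times the integral of the normal curvature. It is $O(\epsilon^2)$, so it vanishes. Parallel transport along $\tilde F$ gives a normal frame $\nu_1$, $\nu_2=\mathbf J\nu_1$, which differs from $\nu^\infty$ by an element of $C_t^\infty H^\infty$.

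The connection $A_\alpha=\partial_\alpha\nu_1\cdot\nu_2$, where $\partial_0=\partial_t$, equals $\partial_\alpha(\nu_1\cdot\nu_2^\infty)$ plus an element of $C_t^\infty(L^1\cap H^\infty)$. We can therefore rotate the frame by the angle $-\Delta^{-1}\partial_aA_a\in C_t^\infty\mathcal E$ to obtain $\partial_aA_a=0$.

Define
$$\nu=\nu_1+i\nu_2,\quad \lambda_{ab}=\nu\cdot\partial_a\partial_bF,\quad q=e^{-\phi}\lambda,\quad \psi=q_{aa},\quad \Gamma=(\nabla\phi,A_1,A_2).$$
Then $\|q\|_2^2=\int|\mathrm{II}|^2d\mu$. We have $\phi,\Gamma,q\in C_t^\infty H^\infty$ and $V,A_0\in C_t^\infty\mathcal E$. Since $\nabla(F-\iota)\in C_tH^\infty$, Lemma 3(i) also gives $q\in C_t\dot H^{-1/2}$.

### The equations

Let $h=e^{-\phi}\psi$, and let $D$ be the covariant derivative, with normal connection $\partial+iA$. Besides the Gauss, Codazzi and Ricci equations, we use the first variation formulas (see [6, §2] or [13, §2]):
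$$\begin{aligned}
(\partial_t-\mathcal L_V)g_{ab}&=2\operatorname{Im}(h\bar\lambda_{ab}),\\
(D_t-\mathcal L_V)\lambda_{ab}&=iD_aD_bh+\gamma\operatorname{Im}(h\bar\lambda_{bc})\lambda_{ac},\\
\partial_tA_a-\partial_aA_0&=\gamma\operatorname{Re}(D_ch\,\bar\lambda_{ac})+V_b(\partial_bA_a-\partial_aA_b).
\end{aligned}\tag{3.1}$$
The Lie derivative of $\lambda$ is taken with the normal connection.

Introduce the div–curl forms
$$Q_{ab}(q,q')=q_{1a}\bar q'_{2b}-q_{2a}\bar q'_{1b},\qquad Q=Q(q,q).$$
The Codazzi equation reads
$$\partial_1q_{2a}-\partial_2q_{1a}=\Gamma\star q.\tag{3.2}$$
The Gauss and Ricci equations, and the trace-free part of the first line of (3.1), give
$$\begin{gathered}
-\Delta\phi=\operatorname{Re}Q_{12},\qquad \partial_1A_2-\partial_2A_1=\tfrac12\operatorname{Im}(Q_{11}+Q_{22}),\\
\partial_1V_1-\partial_2V_2=2\gamma\operatorname{Im}Q_{12},\qquad \partial_1V_2+\partial_2V_1=\gamma\operatorname{Im}(Q_{22}-Q_{11}).
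\end{gathered}\tag{3.3}$$
Thus $\Gamma$ and $V$ are obtained from $Q$ and $\gamma Q$, respectively, by convolution with kernels $x_a/|x|^2$. The trace of the first line of (3.1) gives $\partial_t\phi=V\cdot\nabla\phi+\frac12\operatorname{div}V$.

The tensor $\mathsf T_{ab}=\operatorname{Re}(\psi\bar q_{ab})-\frac12|\psi|^2\delta_{ab}$ is symmetric and trace free, so its covariant divergence is $\gamma\partial_b\mathsf T_{ab}$. By Codazzi, this divergence equals $\gamma\operatorname{Re}(D_ch\,\bar\lambda_{ac})$. Hence $W=-A_0$ satisfies
$$\Delta W=\partial_a\big(\gamma\partial_b\mathsf T_{ab}+V_b(\partial_bA_a-\partial_aA_b)\big).\tag{3.4}$$

Let $\mathcal C$ denote the class of fixed linear combinations of components of
$$\gamma\nabla\Gamma,\qquad\nabla V,\qquad\gamma\,\Gamma\otimes\Gamma,\qquad V\otimes\Gamma.$$
Put $U_a=2\gamma A_a-V_a$. Then $\nabla U$, $\nabla^2\gamma$ and $\partial_t\phi$ belong to $\mathcal C$. So do the Gauss curvature, the normal curvature and $\gamma\operatorname{Im}(h\bar\lambda_{ab})$.

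By Codazzi, $D_aD_bh=D_aD^c\lambda_{cb}=D^cD_c\lambda_{ab}+[D_a,D^c]\lambda_{cb}$. The commutator involves only the Gauss and normal curvatures. Expanding the second line of (3.1) therefore gives
$$(i\partial_t+L)q=\nabla\gamma\star\nabla q+Sq,\tag{3.5}$$
where the matrix $S$ has entries in $\mathcal C$, and
$$L=\partial_a\gamma\partial_a+i\big(U\cdot\nabla+\tfrac12\operatorname{div}U\big)+W.$$

The orthonormal frame $E=(e^{-\phi}\partial_1F,e^{-\phi}\partial_2F,\nu_1,\nu_2)$ satisfies $\nabla E=(q,\bar q,\Gamma)\star E$.

**Lemma 4.** *If $\delta=\|q(t)\|_2$ is sufficiently small, then at time $t$*
$$\|\phi\|_\infty+\|\Gamma\|_2+\|V\|_{L^{2,\infty}}+\sup_j\|V_j\|_2\lesssim\delta^2.$$

*Proof.* Since $\|Q\|_1\lesssim\delta^2$, we have $\|\Gamma\|_{L^{2,\infty}}\lesssim\delta^2$ and $\|\nabla E\|_{L^{2,\infty}}\lesssim\delta$. Both $\Delta\phi$ and $\operatorname{curl}A$ are sums of Jacobians $\{f,g\}=\operatorname{curl}(f\nabla g)$ of entries of $E$. We have
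$$2^{-k}\|P_k\{f,g\}\|_2\lesssim\|\nabla f\|_{L^{2,\infty}}\sum_j2^{-2|j-k|/3}\|\nabla g_j\|_2.$$
To see this, use $L^3\times L^6$ for $j\le k-3$ and $L^\infty\times L^2$ for $|j-k|\le2$. For $j\ge k+3$, use the curl form, $L^3\times L^2$ and Bernstein's inequality.

It follows that $\|\Gamma\|_2\lesssim\delta(\delta+\|\Gamma\|_2)$, so $\|\Gamma\|_2\lesssim\delta^2$. Wente's inequality [4] gives $\|\phi\|_\infty\lesssim\|\nabla E\|_2^2\lesssim\delta^2$. The bounds for $V$ follow from $\|\gamma Q\|_1\lesssim\delta^2$. ∎

## 4. The bootstrap

Define
$$c_k=\sup_j2^{-\frac1{10}(j-k)_+-\frac25(k-j)_+}\|q_j(0)\|_2,\qquad \tau_k=\sum_{j\ge k}c_j^2,\qquad d_k=\min(c_k,\Lambda2^{-6k/5}).$$
Then $\sum c_k^2\lesssim\epsilon^2$, and
$$2^{-2/5}\le c_{k+1}/c_k\le2^{1/10},\qquad 2^{-6/5}\le d_{k+1}/d_k\le2^{1/10},\qquad \tau_{k+1}\approx\tau_k.$$
Since the data are smooth, $c_k=O(2^{-2k/5})$. We can therefore fix $\Lambda$, depending on the data, so large that
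$$\|q_k(0)\|_2\le d_k,\qquad \tau_kc_k\lesssim\epsilon^2d_k,\tag{4.1}$$
with an absolute implicit constant.

On an interval $[0,T]\subset[0,T_*)$, consider the following bounds, for all $z\in\mathbb R^2$:
$$\|q_k\|_{L^\infty L^2}\le Kd_k,\tag{B0}$$
$$\int_0^T\!\!\iint_{|x-y-z|\le R}|q_k(x)|^2|q_j(y)|^2\,dx\,dy\,dt\le K^4R\,2^{-k}d_j^2d_k^2\qquad(j\le k-5,\ R\ge2^{-j}),\tag{B1}$$
$$\|q_j^z\otimes\bar q_k\|_{L^2\dot H^{1/2}}\le K^22^{k/2}\langle2^kz\rangle d_k^2\qquad(|j-k|\le4).\tag{B2}$$

**Proposition 5.** *There is an absolute constant $K_0\ge2$ such that, for every $K$ and all $\epsilon\le\epsilon(K)$, the bounds (B0)–(B2) with constant $K$ imply the same bounds with constant $K_0$.*

In Sections 5–7 we assume (B0)–(B2). Implicit constants may depend on $K$, but not on $T$, $\Lambda$ or the data. Lemma 4 applies with $\delta\lesssim\epsilon$. The scaling $F\mapsto2^kF(2^{-2k}t,2^{-k}x)$ preserves all the hypotheses after a shift of indices, so we can normalize any chosen frequency to $k=0$.

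We record three consequences. By (B2), the embedding $\dot H^{1/2}\subset L^4$, and interpolation with (B0),
$$\|q_k\|_{L^4L^8}\lesssim2^{k/4}d_k,\qquad\|q_k\|_{L^6L^4}\lesssim2^{k/6}d_k.\tag{4.2}$$
By (B1) and $|q_j|^2\lesssim\chi_j*|q_j|^2$, for $j\le k-5$ and all $l,z$,
$$\iint(\chi_l*|q_j|^2)|q_k^z|^2dx\,dt\lesssim2^{\min(j,l)-k}d_j^2d_k^2,\qquad \big\||q_j||q_k^z|\big\|_{L^2L^2}\lesssim2^{(j-k)/2}d_jd_k.\tag{4.3}$$
Finally, (4.3) extends (B2) to any fixed bounded range of $j-k$. By averaging over translations, these estimates persist when smooth multipliers adapted to the respective dyadic annuli are applied to the factors.

## 5. Square-integrability of the coefficients

Write $Q=\sum_nQ^{(n)}$, where $Q^{(n)}=\sum_{\max(j,j')=n}Q(q_j,q_{j'})$.

**Lemma 6.** *For $Z\in\mathcal C$,*
$$\|Q^{(n)}\|_{L^2\dot H^{-1/2}}\lesssim2^{-n/2}c_n^2,\tag{5.1}$$
$$2^k\|P_k(\Gamma,V,U,\nabla\gamma)\|_{L^2L^2}+\|Z_k\|_{L^2L^2}\lesssim c_k^2.\tag{5.2}$$
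*In particular, $\|(\Gamma,V,U,\nabla\gamma)\|_{L^2L^\infty}+\|Z\|_{L^2L^2}\lesssim\epsilon^2$.*

*For each integer $m$ there is a decomposition $W=W^1+W^2+W^3$ such that*
$$\begin{gathered}
\|W^1_k\|_{L^2L^2}\lesssim\tau_k\quad(k\le m),\\
\|W^2\|_{L^2\dot H^{1/2}}\lesssim2^{m/2}\epsilon^2,\qquad\|\nabla W^2\|_{L^2L^2}\lesssim2^mc_m^2,\\
W^3=\Delta^{-1}\partial_a\partial_b(\gamma\mathsf T^3_{ab}),\qquad|\mathsf T^3|\lesssim\sum_{p\ge m}|q_p|^2.
\end{gathered}\tag{5.3}$$

*Proof.* Let $\kappa=\sup_k2^kc_k^{-2}\|\Gamma_k\|_{L^2L^2}$. This is finite, because $\Gamma\in C_tH^\infty$ and $c_k$ is at least a positive multiple of $\min(2^{k/10},2^{-2k/5})$. Bernstein's inequality gives $\|\Gamma\|_{L^2L^\infty}\lesssim\kappa\epsilon^2$. Splitting $q$ into frequencies near, below and above $2^n$, we get
$$\|P_n(\Gamma\star q)\|_{L^2L^2}\lesssim\kappa\Big(\epsilon^2c_n+\sum_{j<n}2^{j-n}c_jc_n^2+\sum_{j>n}2^{n-j}c_j^3\Big)\lesssim\kappa\epsilon^2c_n.$$

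The terms of $Q^{(n)}$ with $|j-j'|\ge5$ have frequency comparable to $2^n$. By (4.3), their total $L^2L^2$ norm is at most a constant times
$$\sum_{j<n}2^{(j-n)/2}c_jc_n\lesssim c_n^2.\tag{5.4}$$

For the other terms, use the Hodge decomposition $P_jq_{ba}=\partial_b\varphi_a+r_{ba}$, with $\varphi_a=\Delta^{-1}\partial_bP_jq_{ba}$. By (3.2), $\|r\|_{L^2L^2}\lesssim2^{-n}\kappa\epsilon^2c_n$, and
$$Q_{ac}(q_j,q_{j'})=\partial_1(\varphi_aP_{j'}\bar q_{2c})-\partial_2(\varphi_aP_{j'}\bar q_{1c})-\varphi_a\overline{P_{j'}(\Gamma\star q)}+Q_{ac}(r,q_{j'}).$$
By (B2), the first two terms are $O(2^{-n/2}c_n^2)$ in $L^2\dot H^{-1/2}$. The last two are $O(2^{-n}\kappa\epsilon^2c_n^2)$ in $L^2L^1$. For functions of frequency $O(2^n)$ we have $\|f\|_{\dot H^{-1/2}}\lesssim2^{n/2}\|f\|_1$. This proves (5.1) with an additional factor $1+\kappa\epsilon^2$. Consequently
$$\|P_kQ\|_{L^2L^2}\lesssim(1+\kappa\epsilon^2)\sum_{n\ge k-3}2^{(k-n)/2}c_n^2\lesssim(1+\kappa\epsilon^2)c_k^2.$$
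By (3.3), $\kappa\lesssim1+\kappa\epsilon^2$, so $\kappa\lesssim1$. This proves (5.1), and (5.2) for $\Gamma$. Lemma 3(ii) gives (5.2) for $V$.

For $X,X'\in\{\Gamma,V\}$, put the factor of higher frequency in $L^2L^2$ and apply Lemma 4 to the other. This gives
$$\|P_k(X\otimes X')\|_{L^2L^2}\lesssim\epsilon^2\sum_{j\ge k-3}2^{k-j}c_j^2\lesssim c_k^2.$$
Lemma 3(ii) now gives (5.2) for all of $\mathcal C$, and hence for $U$ and $\nabla\gamma$.

Finally, expand $\mathsf T$ in pairs $(q_j,q_{j'})$. Let $\mathsf T^1$ contain the pairs with $|j-j'|\ge5$. Of the remaining pairs, let $\mathsf T^2$ contain those with $\min(j,j')<m$, and let $\mathsf T^3$ contain the rest. By (5.4), (B2) and (B0),
$$\|P_j\mathsf T^1\|_{L^2L^2}\lesssim c_j^2,\qquad\|\mathsf T^2\|_{L^2\dot H^s}\lesssim\sum_{j\le m}2^{sj}c_j^2\quad(s=\tfrac12,1),\qquad\|\mathsf T^3\|_{L^\infty L^1}\lesssim\tau_m.$$
Set $W^2=\Delta^{-1}\partial_a(\gamma\partial_b\mathsf T^2_{ab})$. Its bounds follow from Lemma 3(i) and the boundedness of $\gamma$. By (3.4), what remains is
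$$W^1=\Delta^{-1}\partial_a\big(\gamma\partial_b\mathsf T^1_{ab}+V_b(\partial_bA_a-\partial_aA_b)-\partial_b\gamma\,\mathsf T^3_{ab}\big).$$
Lemma 3(ii), (iii) and Bernstein's inequality give, for $k\le m$,
$$\|W_k^1\|_{L^2L^2}\lesssim\sum_j2^{\min(j,k)-k}c_j^2+\|\nabla\gamma\|_{L^2L^\infty}\tau_m\lesssim\tau_k.\qquad∎$$

## 6. The coefficients seen by a wave of frequency one

Set $\rho=d_0^{-2}\sum_{|j|\le30}|q_j|^2$. By (B0) and (4.2), $\rho$ is $O(1)$ in $L^\infty(L^1\cap L^\infty)$ and in $L^2L^4$. Interpolation and the inequality $\|\mathcal If\|_\infty\lesssim\|f\|_1^{1/3}\|f\|_4^{2/3}$ give
$$\|\rho\|_{L^6L^{4/3}}+\|\mathcal I\rho\|_{L^3L^\infty}\lesssim1.\tag{6.1}$$

Define
$$\|f\|_{Y_1}=\sup_z\iint|f|\rho^z\,dx\,dt,\qquad Y=Y_1+L^2\dot H^{-1/2}.$$
Both norms are translation invariant, and $L^\infty\mathcal M$ acts boundedly on $Y$. By (4.3) and (6.1),
$$\begin{gathered}
\|\chi_l*|q_j|^2\|_{Y_1}\lesssim2^{\min(j,l)}c_j^2\quad(j\le-35),\qquad\||q_p|^2\|_{Y_1}\lesssim2^{-p}c_p^2\quad(p\ge35),\\
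\|\mathcal If\|_{Y_1}\lesssim\|f\|_{L^{3/2}L^1},\qquad\|f\|_{Y_1}\lesssim\|f\|_{L^1L^2}.
\end{gathered}\tag{6.2}$$

**Lemma 7.** *For $Z\in\mathcal C$,*
$$\|Z\|_Y+\|\nabla W_{\le0}\|_Y+\|\nabla\gamma\|_Y+\sup_z\|U\rho^z\|_{L^{3/2}L^1}\lesssim\epsilon^2.$$

*Proof.* **Step 1: $Z$, $U$ and $W$.** For $l\le0$, put $\Theta_l=2^{-l}\chi_l*|q_{\le-40}|^2$, and let $\Theta=\sum_{l\le0}\Theta_l$. By (6.2) and Minkowski's inequality,
$$\|\Theta_l\|_{Y_1}\lesssim\langle l\rangle^2\epsilon^2,\qquad\|\Theta_l\|_{L^\infty L^\infty}\lesssim2^l\epsilon^2.$$
Interpolating and summing in $l$, we get
$$\|\Theta\|_{L^r(\rho^zdx\,dt)}\lesssim\epsilon^2\qquad(r=\tfrac32,2).\tag{6.3}$$

Write $Q=Q(q_{\le-40},q_{\le-40})+Q'$. By (5.1), $Q'$ and $\gamma Q'$ are $O(\epsilon^2)$ in $L^2\dot H^{-1/2}$. Since $\mathcal I|q_{\le-40}|^2\lesssim\Theta$, the equations (3.3) give
$$|\Gamma|+|V|\lesssim\Theta+\Xi,\qquad\|\Xi\|_{L^2L^4}\lesssim\epsilon^2.$$
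With (6.1)–(6.3), this bounds $(|\Gamma|+|V|)^2$ in $Y_1$ and $U\rho^z$ in $L^{3/2}L^1$.

The same splitting writes $P_{\le0}\nabla(\Gamma,V)$ as $O(\sum_{l\le0}2^l\Theta_l)$ plus a term that is $O(\epsilon^2)$ in $L^2\dot H^{-1/2}$. By (5.2), $P_{>0}\nabla(\Gamma,V)$ is also $O(\epsilon^2)$ in $L^2\dot H^{-1/2}$. This proves the bound for $Z$.

For $W$, use (5.3) with $m=40$. The terms $\nabla W^1_{\le0}$ and $\nabla W^2_{\le0}$ are $O(\epsilon^2)$ in $L^2\dot H^{-1/2}$. The operator $P_{\le0}\nabla\Delta^{-1}\partial_a\partial_b$ has an integrable kernel, so (6.2) bounds $\nabla W^3_{\le0}$ in $Y_1$.

**Step 2: an identity for the metric.** Since $\nabla\gamma=-\gamma^2\nabla e^{2\phi}$ and $\|\nabla^2e^{2\phi}\|_{L^2L^2}\lesssim\epsilon^2$, it remains to bound $P_{\le-60}\nabla e^{2\phi}$ in $Y$.

Let $\mathcal D$ be the symmetric bilinear form on $\mathbb R^4$-valued functions given by
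$$\begin{aligned}\mathcal D(f,f)&=\partial_1^2f\cdot\partial_2^2f-|\partial_1\partial_2f|^2\\&=\partial_1\partial_2(\partial_1f\cdot\partial_2f)-\tfrac12\partial_1^2|\partial_2f|^2-\tfrac12\partial_2^2|\partial_1f|^2.\end{aligned}\tag{6.4}$$
Conformality gives the exact identity
$$\Delta e^{2\phi}=-2\mathcal D(F,F)=-2\sum_{j,j'}\mathcal D(F_j,F_{j'}).$$
After applying $P_{\le-60}$, only two kinds of pairs remain. Step 3 treats those with $\max(j,j')>-50$ and $|j-j'|\le2$. Step 4 treats those with $j,j'\le-50$.

Put $N=e^\phi\nu$, so that $\Delta F=\operatorname{Re}(\bar N\psi)$. Lemma 4, (5.2) and Bernstein's inequality give $\|\Gamma_k\|_{L^6L^4}\lesssim2^{k/6}\epsilon$. Since $\nabla N=(q,\bar q,\Gamma)\star e^\phi E$, Lemma 3(ii) and (4.2) yield
$$\|N\|_{L^\infty L^\infty}+\|\nabla N\|_{L^\infty L^2}\lesssim1,\qquad\|P_k(\psi,\nabla N,\Delta F)\|_{L^6L^4}\lesssim2^{k/6}\epsilon.\tag{6.5}$$

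**Step 3: comparable frequencies above $2^{-50}$.** By the second form in (6.4), it suffices to prove
$$\|\partial_aF_j\cdot\partial_bF_{j'}\|_{L^2\dot H^{1/2}}\lesssim2^{-3j/2}\epsilon^2\qquad(|j-j'|\le2)\tag{6.6}$$
and sum over $j\ge-52$. By scaling, take $j=0$.

Let $\Pi=\partial_a\Delta^{-1}P_0$. Then $\partial_aP_0F=\operatorname{Re}(\bar N\,\Pi\psi)+\operatorname{Re}[\Pi,\bar N]\psi$. In the commutator, use the mean value theorem for $N_{\le-10}$, and estimate the two terms separately for $N_l$ with $l>-10$. By (6.5),
$$\|[\Pi,\bar N]\psi\|_{L^3L^2}\lesssim\epsilon\|\nabla N_{\le-10}\|_{L^6L^4}+\sum_{l>-10}\|N_l\|_{L^6L^4}\sum_{n\le l+15}\|\psi_n\|_{L^6L^4}\lesssim\epsilon^2.$$
The same holds for $\Pi'=\partial_b\Delta^{-1}P_{j'}$. Since $\nu_1,\nu_2$ are orthonormal,
$$\partial_aP_0F\cdot\partial_bF_{j'}=e^{2\phi}\operatorname{Re}(\Pi\psi\,\overline{\Pi'\psi})+O_{L^2L^{4/3}}(\epsilon^3).$$
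The first term is $O(\epsilon^2)$ in $L^2\dot H^{1/2}$ by (B2) and Lemma 3(i). Now apply $P_{\le10}$, which fixes the left side and maps $L^{4/3}$ to $\dot H^{1/2}$. This proves (6.6).

**Step 4: low frequencies.** Let $\omega(x)=|x|^{-3/2}$, and define
$$\Omega_j[f]=\big(2^{-j/2}\,\omega*|f_j|^2\big)^{1/2},\qquad\Omega_j=\Omega_j[\Delta F].$$
Since $\chi_l\lesssim2^{l/2}\omega$,
$$\chi_l*\big(|\nabla^2F_j|^2+2^{2j}|\nabla F_j|^2\big)\lesssim2^{(j+\min(j,l))/2}\,\Omega_j^2.$$
We apply Cauchy–Schwarz, using the first form in (6.4) for separated frequencies and the second for comparable ones. For $j'\le j$, the nonzero terms satisfy
$$|P_l\nabla\Delta^{-1}\mathcal D(F_j,F_{j'})|\lesssim\begin{cases}2^{(j'-j)/2}\,\Omega_j\Omega_{j'},&j'\le j-3,\ |l-j|\le2,\\2^{3(l-j)/2}\,\Omega_j\Omega_{j'},&j'\ge j-2,\ l\le j+3.\end{cases}$$
Summing gives the pointwise Wente-type estimate
$$\Big|P_{\le-60}\nabla\Delta^{-1}\sum_{j,j'\le-50}\mathcal D(F_j,F_{j'})\Big|\lesssim\sum_{j\le-50}\Omega_j^2.\tag{6.7}$$

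For $j\le-50$ we have
$$P_j(\bar N\psi)=\sum_{n\le-40}P_j(\bar N\psi_n)+P_j\eta,\qquad\eta=\sum_{n>-40}\ \sum_{|n'-n|\le2}\bar N_{n'}\psi_n.$$
By (6.5), $\|\eta\|_{L^3L^2}\lesssim\epsilon^2$. Also,
$$|P_j(\bar N\psi_n)|^2\lesssim2^{-2(n-j)_+}\chi_j*|\psi_n|^2.$$
For $n\le j+2$ this uses only the boundedness of $N$. For $n\ge j+3$ it follows from Cauchy–Schwarz and $\|N_{n'}\|_2\lesssim2^{-n'}$.

Since $\omega*\chi_j\lesssim(2^{-j}+|x|)^{-3/2}$, we obtain
$$\Omega_j[\bar N\psi_n]\lesssim2^{-|j-n|/4}\Omega_n[\psi],\qquad\sum_j\Omega_j[\eta]^2\lesssim\mathcal I|\eta|^2.$$
The right side of (6.7) is therefore bounded by a constant times $\sum_{n\le-40}\Omega_n[\psi]^2+\mathcal I|\eta|^2$. By (6.2), $\|\mathcal I|\eta|^2\|_{Y_1}\lesssim\epsilon^4$, and
$$\|\Omega_n[\psi]^2\|_{Y_1}\lesssim2^{-n/2}\sum_l2^{-l/2}2^{\min(n,l)}c_n^2\lesssim c_n^2.$$
Summing in $n$ completes the proof. ∎

## 7. Closing the bootstrap

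### Balance laws

Write $Z_\flat=P_{\le-20}Z$, and let $L_\flat$ be $L$ with coefficients $\gamma_\flat,U_\flat,W_\flat$. Consider
$$v=v_1+\zeta v_2^z,\qquad|\zeta|\le1,\tag{7.1}$$
where $v_1$ is a component of $P_0q$ and $v_2$ is a component of $q_j$, with $|j|\le4$. Set
$$M=|v|^2,\qquad p_a=\operatorname{Im}(\bar v\partial_av),\qquad J_a=2\gamma_\flat p_a.$$

**Lemma 8.** *We have*
$$\begin{aligned}
\partial_tM+\partial_a(J_a+U_{\flat,a}M)&=e_0,\\
\partial_tJ_a+\partial_b\big(4\gamma_\flat^2\operatorname{Re}(\partial_av\,\partial_b\bar v)+U_{\flat,b}J_a\big)-\partial_a\partial_b(\gamma_\flat^2\partial_bM)&=e_a,
\end{aligned}\tag{7.2}$$
*where*
$$\Big|\iint b\,e_\alpha\,dx\,dt\Big|\lesssim\epsilon^2d_0^2\langle z\rangle^2\|b\|_{L^\infty\mathcal M}\qquad(\alpha=0,1,2).$$

*Proof.* Let $\|b\|_{L^\infty\mathcal M}\le1$. Suppose $w,w'$ are components of derivatives, of bounded order, of pieces $q_n$ with $|n|\le30$. By (B2), Lemma 3(i) and the definition of $Y$,
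$$\Big|\iint b\,Z\,w^y\,\overline{(w')^{y'}}\Big|\lesssim\langle y-y'\rangle\|Z\|_Y\,d_0^2.\tag{7.3}$$

Put $f^{(j)}=(i\partial_t+L_\flat)q_j$, for $|j|\le4$. We claim that, when $w$ comes from a piece with $|n|\le4$,
$$\Big|\iint b\,f^{(j)}\,\overline{w^y}\Big|\lesssim\epsilon^2d_0^2\langle y\rangle.\tag{7.4}$$
By (3.5),
$$f^{(j)}=[L_\flat,P_j]q+P_j(\nabla\gamma_\flat\star\nabla q+S_\flat q)+f_{\rm hi},$$
where $f_{\rm hi}$ contains the coefficient frequencies $l>-20$. Below, we always expand $P_j$ as an average of translations.

In the first two terms, only $q_n$ with $|n|\le7$ contributes. By Lemma 7, $\nabla\gamma_\flat$, $S_\flat$ and the gradient of every coefficient of $L_\flat$ are $O(\epsilon^2)$ in $Y$. If $k_j$ is the kernel of $P_j$, then
$$[Z_\flat,P_j]f(x)=\int\!\!\int_0^1k_j(y')\,y'\cdot\nabla Z_\flat(x-sy')\,f(x-y')\,ds\,dy'.$$
So (7.3) proves (7.4) for these two terms.

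The term $f_{\rm hi}$ is a sum of expressions $P_j(Z_l\partial^\alpha q_n)$ with $l>-20$. Here $Z=\gamma$ if $|\alpha|=2$, $Z$ is $\nabla\gamma$ or $U$ if $|\alpha|=1$, and $Z\in\mathcal C$ or $Z=W$ if $\alpha=0$. The frequency supports force $n\le l+30$ and $l=n_++O(1)$. Split $W_l$ by (5.3) with $m=l+60$. Except for $W_l^3$, Lemma 6 gives
$$2^{|\alpha|l}\|Z_l\|_{L^2L^2}\lesssim\tau_l.$$
Use (7.3) if $|n|\le30$, and (4.3) otherwise. The contribution to (7.4) is at most a constant times
$$\tau_{n_+}2^{-|n|/2}d_nd_0\langle y\rangle.\tag{7.5}$$
For the excepted term we have $|W_l^3|\lesssim\sum_{p\ge l+60}\chi_l*|q_p|^2$. Pair one factor $q_p$ with $q_n$ and the other with $w$. By (4.3), the contribution is at most a constant times $\sum_{p\ge l+60}2^{n/2-p}c_p^2d_nd_0$, which is also bounded by (7.5).

The sum of (7.5) over $n\ge0$ is $O(\epsilon^2d_0^2\langle y\rangle)$. For $n<0$ we use $d_n\le c_n\le2^{2|n|/5}c_0$, so the sum is $O(\tau_0c_0d_0\langle y\rangle)$. By (4.1), this proves (7.4).

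Next,
$$(i\partial_t+L_\flat)q_j^z=(f^{(j)})^z+(L_\flat-L_\flat^z)q_j^z,$$
and the coefficients of $L_\flat-L_\flat^z$ are $O(\epsilon^2|z|)$ in $Y$. The function $f=(i\partial_t+L_\flat)v$ has bounded frequency support, so $\nabla f$ is an average of its translates. Hence (7.3) and (7.4) give
$$\Big|\iint b\,\partial^\alpha f\,\partial^\beta\bar v\Big|\lesssim\epsilon^2d_0^2\langle z\rangle^2\qquad(|\alpha|+|\beta|\le1).\tag{7.6}$$

Dropping the subscript $\flat$, direct differentiation gives $e_0=2\operatorname{Im}(\bar vf)$ and
$$\begin{aligned}
&\partial_tp_a+\partial_b\big(2\gamma\operatorname{Re}(\partial_av\,\partial_b\bar v)+U_bp_a\big)-\tfrac12\partial_a\partial_b(\gamma\partial_bM)\\
&\qquad=-\partial_a\gamma|\nabla v|^2-\partial_aU_b\,p_b+\partial_aW\,M+\operatorname{Re}(\bar f\partial_av-\bar v\partial_af).
\end{aligned}$$
Multiply by $2\gamma$ and move this factor inside the derivatives to obtain (7.2). The terms containing $f$ are covered by (7.6). Every other error is a product of three factors:

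- an expression $\partial^\alpha v\,\partial^\beta\bar v$;
- one of $\partial_t\gamma_\flat$, $\nabla\gamma_\flat$, $\nabla^2\gamma_\flat$, $\nabla U_\flat$, $\nabla W_\flat$, which is $O(\epsilon^2)$ in $Y$ by Lemma 7;
- one of $1$, $\gamma_\flat$, $\nabla\gamma_\flat$, $U_\flat$, which is $O(1)$ in $L^\infty\mathcal M$ by Lemma 4.

These errors are covered by (7.3). ∎

Below, $C_0$ denotes absolute constants, independent of $K$. Taking $z=0$, $\zeta=0$ and $b=1_{[0,t]}$ in Lemma 8, and rescaling, gives
$$\|q_k\|_{L^\infty L^2}\le2d_k.\tag{7.7}$$
This improves (B0). Taking $\zeta=\pm1$ instead shows that $\operatorname{Re}\langle q_j,q_k\rangle$ changes by $O(\epsilon^2d_k^2)$ for $|j-k|\le1$. Summing,
$$\big|\|q(t)\|_2^2-\epsilon^2\big|\lesssim\epsilon^4.\tag{7.8}$$

### The interaction identity

Let $v(t,x)$ and $w(t,y)$ satisfy laws of the form (7.2), each with its own truncated coefficients. We drop $\flat$ and put primes on the quantities attached to $w$, which are evaluated at $y$. Let
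$$\sigma(x)=(R^2+|x-x_0|^2)^{1/2},\qquad I(t)=\iint\sigma_a(x-y)\,(J_aM'-MJ_a')\,dx\,dy,$$
where subscripts on $\sigma$ denote derivatives. The function $\sigma$ is convex, $|\nabla^n\sigma|\lesssim\sigma^{1-n}$, and $\|\nabla\sigma\|_{\mathcal M}\le C_0$. Integration by parts gives
$$\begin{aligned}
\frac{dI}{dt}={}&\iint\sigma_{ab}B_{ab}+\iint\sigma_{ab}(U_b-U_b')(J_aM'-MJ_a')\\
&+\iint\sigma_a\,(e_aM'+J_ae_0'-e_0J_a'-Me_a'),
\end{aligned}\tag{7.9}$$
where
$$B_{ab}=4\gamma^2\operatorname{Re}(\partial_av\,\partial_b\bar v)M'+4\gamma'^2M\operatorname{Re}(\partial_aw\,\partial_b\bar w)-2J_aJ_b'+(\gamma^2+\gamma'^2)\partial_aM\partial_bM'.$$
Put $X=\gamma\bar w\nabla v+\gamma'v\nabla\bar w$ and $\tilde X=\gamma w\nabla v-\gamma'v\nabla w$. Since $\bar v\partial_av=\frac12\partial_aM+ip_a$, we have, after symmetrizing in $a,b$,
$$B_{ab}=4\operatorname{Re}(X_a\bar X_b)+(\gamma-\gamma')^2\partial_aM\partial_bM'=4\operatorname{Re}(\tilde X_a\overline{\tilde X_b})+(\gamma+\gamma')^2\partial_aM\partial_bM'.\tag{7.10}$$
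Because $\|\sigma_a*f\|_{\mathcal M}\lesssim\|f\|_1$, Lemma 8 controls the time integral of the second line of (7.9).

### Improvement of (B2)

Take $w=v$ as in (7.1), $x_0=0$, and let $R\to0$. By (7.7), $|I|\le C_0d_0^4$. The second line of (7.9) contributes $O(\epsilon^2d_0^4\langle z\rangle^2)$.

Put $\varrho=|v|^2+|\nabla v|^2$. By Lemma 7 and (6.1), the term containing $U$ contributes at most a constant times
$$\|U_\flat\varrho\|_{L^{3/2}L^1}\|\mathcal I\varrho\|_{L^3L^\infty}\lesssim\epsilon^2d_0^4.$$

Use the second form in (7.10) and discard the nonnegative term in $\tilde X$. Convolution with $\partial_a\partial_b|x|$ has symbol $2\pi\xi_a\xi_b|\xi|^{-3}$. Since $\|\gamma_\flat-1\|_{\mathcal M}\lesssim\epsilon^2$, Lemma 3(i) gives
$$\iint\sigma_{ab}(x-y)(\gamma(x)+\gamma(y))^2\partial_aM(x)\partial_bM(y)\,dx\,dy=(8\pi+O(\epsilon^2))\|M\|_{\dot H^{1/2}}^2.$$
For small $\epsilon$ we conclude that $\||v|^2\|_{L^2\dot H^{1/2}}\le C_0\langle z\rangle d_0^2$. Polarization with $\zeta=\pm1,\pm i$ gives (B2) with an absolute constant.

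### Improvement of (B1)

Let $v$ be a component of $P_0q$, let $w$ be a component of $q_j$ with $j\le-5$, and let $R\ge2^{-j}$. The rescaled Lemma 8 applies to $w$, with bounds $\epsilon^2d_j^2$ for $e_0'$ and $2^j\epsilon^2d_j^2$ for $e_a'$. Thus $|I|\le C_0d_0^2d_j^2$, and the second line of (7.9) contributes $O(\epsilon^2d_0^2d_j^2)$.

Now put $\varrho=(|v|^2+|\nabla v|^2)(x)\,(|w|^2+|\nabla w|^2)(y)$. Applying (B1) at the radii $2^nR$, $n\ge0$, and then Cauchy–Schwarz, gives
$$\iiint\sigma^{-2}\varrho\lesssim d_0^2d_j^2,\qquad\Big\|\iint\sigma^{-1}\varrho\,dx\,dy\Big\|_{L^2_t}\lesssim d_0^2d_j^2.$$
Use the first form in (7.10), and integrate the term $(\gamma-\gamma')^2\partial_aM\partial_bM'$ by parts once in $x$. This term and the term containing $U$ are together bounded by a constant times
$$\iiint\Big(\epsilon^2\sigma^{-2}+\big(\|U(t)\|_\infty+\|\nabla\gamma(t)\|_\infty\big)\sigma^{-1}\Big)\varrho\lesssim\epsilon^2d_0^2d_j^2,$$
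where $U,\gamma$ are the untruncated coefficients and we used Lemma 6.

Define
$$\|f\|_{(R)}^2=\sup_{x_0}R^{-1}\iiint_{|x-y-x_0|\le R}|f|^2.$$
Since $\nabla^2\sigma\ge(4R)^{-1}\mathrm{Id}$ on the ball $|x-x_0|\le R$, we have proved $\|X\|_{(R)}\le C_0d_0d_j$. Also
$$X=(\nabla_x+\nabla_y)(v\bar w)+O(\epsilon^2\varrho^{1/2}).$$
By (B1), it follows that $\|(\nabla_x+\nabla_y)(v\bar w)\|_{(R)}\le C_0d_0d_j$ for small $\epsilon$.

The Fourier transform of $v(x)\bar w(y)$ is supported where $\frac14\le|\xi+\xi'|\le4$. Hence $v\bar w$ is an average, against a fixed Schwartz kernel, of diagonal translates of $(\nabla_x+\nabla_y)(v\bar w)$. Therefore $\|v\bar w\|_{(R)}\le C_0d_0d_j$. This is (B1) with an absolute constant, and Proposition 5 is proved. ∎

### Proof of Theorem 1(a), (b)

Let $K(T)$ be the least $K\ge1$ for which (B0)–(B2) hold on $[0,T]$. We have $q\in C_t(\dot H^{-1/2}\cap H^\infty)$, and $d_k$ is at least a positive multiple of $\min(2^{k/10},2^{-6k/5})$. Hence $\sup_k\|q_k(t)\|_2/d_k$ is continuous in $t$. For the same reason, the normalized time integrands in (B1) and (B2) are bounded on compact time intervals, uniformly in all parameters. So $K(T)$ is finite and continuous, and $K(0)=1$.

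Proposition 5 with $K=2K_0$ now gives $K(T)\le K_0$ for all $T<T_*$. By Bernstein's inequality and (4.2),
$$\|\mathrm{II}\|_{L^\infty L^\infty}\lesssim\sum_k2^kd_k<\infty,\qquad\|\mathrm{II}\|_{L^4L^\infty}\lesssim\sum_k2^{k/2}d_k<\infty.$$
By (2.1), $T_*=\infty$. With (7.8), this proves (a) and (b). We also have $q\in L^\infty H^{11/10}$. ∎

## 8. Scattering

In this section $\lesssim_F$ allows dependence on the solution.

### The surface becomes a graph

Let $G=\gamma\,\partial_1F\wedge\partial_2F$ be the Gauss map, and let $G_\infty$ be its value at infinity. Then
$$\tfrac12|G-G_\infty|^2d\mu=d\mu-dF^1\wedge dF^2.$$
In the parametrization (1.1), $d\mu$ is constant in time. The time derivative of $dF^1\wedge dF^2$ is the differential of a form of size $O(|\mathbf H||G-G_\infty|)$, which is integrable. Hence
$$\int|G-G_\infty|^2d\mu\quad\text{is conserved.}\tag{8.1}$$

In conformal coordinates $|\nabla G|\lesssim|\mathrm{II}|$. The inequality $\|f\|_\infty^2\lesssim\|f\|_2\|\nabla f\|_\infty$ therefore gives
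$$y(t):=\int|G-G_\infty|^4d\mu\lesssim_F\|\mathrm{II}(t)\|_\infty\in L^4_t.$$
Under (1.1), $\partial_tG$ is linear in $\nabla^\perp\mathbf H$, with coefficients depending smoothly on $G$. One integration by parts gives $|y'|\lesssim\int|\mathrm{II}|^2d\mu$. Thus $y$ is Lipschitz, and so $y(t)\to0$. Since $G$ is uniformly Lipschitz in space, $\|G-G_\infty\|_\infty\to0$.

For large $t$, the projection $\Psi=(F^1,F^2)$ is therefore a proper local diffeomorphism of $\mathbb R^2$, with $\nabla\Psi$ and its inverse uniformly bounded. So $\Psi$ is uniformly bi-Lipschitz, and the surface is the graph of some $u\in C_t^\infty H^\infty$. Moreover,
$$q_{ab}=e^{-\phi}\,\nu\cdot\big(0,(\nabla^2u\circ\Psi)(\partial_a\Psi,\partial_b\Psi)\big).\tag{8.2}$$
As long as $|\nabla u|\le1$, this is an invertible real-linear relation between $q$ and $\nabla^2u\circ\Psi$, with coefficients smooth in $(\phi,E)$.

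Since $q\in L^\infty H^{11/10}$, (3.3) and Lemma 4 give $\Gamma\in L^\infty(H^1\cap L^\infty)$. Thus $(\phi,E)$ is uniformly Lipschitz. Differentiating (8.2) expresses $\nabla^3u\circ\Psi$ through $\nabla q$ and products of $q$ with $q$ or $\Gamma$, with bounded Lipschitz coefficients. The space $H^{1/10}$ is invariant under bi-Lipschitz changes of variable. Hence $w=\nabla u$ satisfies, for large $t$,
$$\|w(t)\|_{H^{21/10}}\lesssim_F1,\qquad\|\nabla w(t)\|_2\lesssim\epsilon,\qquad\|w(t)\|_\infty\to0.\tag{8.3}$$

### A Strichartz bound

The flow of a graph is $(0,u_t)^\perp=\mathbf J(0,g^{ab}\partial_a\partial_bu)^\perp$. After solving for $u_t$, the coefficients are smooth and even in $\nabla u$. Thus
$$iu_t+\Delta u=\mathcal N=\mathsf c(w)\nabla w,\qquad\mathsf c(w)=\mathsf c_2(w,w)+O(|w|^3),$$
where $\mathsf c$ is smooth and $\mathsf c_2$ is real bilinear.

On an interval $[T,T']$, let $\|\cdot\|_*$ be the dual Strichartz norm $L^{3/2}L^{6/5}$, and set
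$$X_k=\|w_k(T)\|_2+\|\nabla\mathcal N_k\|_*.$$
The Strichartz and Littlewood–Paley inequalities give
$$\|w_k\|_{L^3L^6\cap L^6L^3}\lesssim X_k,\qquad\|w\|_{L^3L^6\cap L^6L^3}\lesssim\|X\|_{\ell^2},\qquad\sum_k\|f_k\|_*^2\lesssim\|f\|_*^2.$$
By (8.3), for a suitable $\Lambda'$,
$$2^{2k}\|w_k\|_{L^\infty L^2}\lesssim\beta_k:=\min(\epsilon2^k,\Lambda'2^{-k/10}).$$
Note that $\sum\beta_k<\infty$ and $\beta_k\|w_k(T)\|_2\lesssim\epsilon^2$.

Put $M_0=4+4\sup_t\|w(t)\|_2$, the supremum being over the times in (8.3). We claim that, for $T$ large and all $T'\ge T$,
$$\|X\|_{\ell^2}\le M_0,\qquad\sup_k\beta_kX_k\le\epsilon.\tag{8.4}$$
These bounds hold at $T'=T$. By continuity, it suffices to assume them and improve them by a factor of two. Below, $o(1)$ tends to zero as $T\to\infty$, uniformly in $T'$.

By $\|\nabla w\|_3^2\lesssim\|w\|_6\|\nabla^2w\|_2$, the terms of order at least four in $\nabla\mathcal N$ have norm at most a constant times
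$$\|w\|_{L^\infty L^\infty}\|w\|_{L^3L^6}^2\|\nabla^2w\|_{L^\infty L^2}=o(1).$$
The same computation gives $\|\nabla\mathcal N\|_*\lesssim_F1$.

Write the cubic part of $\nabla\mathcal N$ as $\sum_n(\mathcal R_n'+\mathcal R_n'')$, where $n$ is the largest of the three frequency indices. The term $\mathcal R_n'$ contains the products in which all three indices are at least $n-5$. Placing $w_n$ in $L^\infty L^2$ and the other factors in $L^3L^6$ gives
$$\Big\|P_k\sum_n\mathcal R_n'\Big\|_*\lesssim\sum_{j\ge k-9}2^{k-j}\beta_jX_j^2,\qquad\|\mathcal R_n''\|_*\lesssim\beta_nM_0^2.$$

We next show that $\|\mathcal R_n''\|_*=o(1)$ for each fixed $n$. Up to derivatives and conjugates, $\mathcal R_n''$ is a finite sum of products of $w_n$, $w_{\le n-6}$ and a third factor bounded in $L^6L^3$.

Tao's bilinear restriction theorem [16] states that
$$\|e^{it\Delta}f\,e^{it\Delta}g\|_{L^r(\mathbb R^{1+2})}\lesssim\|f\|_2\|g\|_2\qquad(r>5/3)$$
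when $\hat f$ and $\hat g$ are supported in fixed disjoint compact sets. Take $r=9/5$. Since $3/2<9/5$, the Christ–Kiselev lemma [1], applied to each factor in turn, extends this estimate to solutions with forcing in $L^{3/2}L^{6/5}$.

The product of the first two factors is therefore bounded in $L^{9/5}_{t,x}$, uniformly in $T,T'$. It is $o(1)$ in $L^\infty_{t,x}$ by (8.3), and hence also in $L^2_{t,x}$. Hölder's inequality gives $\|\mathcal R_n''\|_*=o(1)$. Since $\sum\beta_n<\infty$, we get $\sum_n\|\mathcal R_n''\|_*=o(1)$.

Altogether, with an absolute constant $C$,
$$X_k\le\|w_k(T)\|_2+C\sum_{j\ge k-9}2^{k-j}\beta_jX_j^2+\eta_k,\qquad\|\eta\|_{\ell^2}=o(1).$$
Use (8.4) and the bound $\beta_k/\beta_j\lesssim2^{(j-k)/10}$ for $j\ge k-9$. This gives
$$\|X\|_{\ell^2}\le\|w(T)\|_2+C\epsilon M_0+o(1),\qquad\sup_k\beta_kX_k\le C\epsilon^2+o(1).$$
For small $\epsilon_0$ and large $T$, both bounds in (8.4) improve by a factor of two. The claim follows.

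On $[T,\infty)$ we now have $\|\mathcal N\|_*\lesssim\|w\|_{L^3L^6}^2\|\nabla w\|_{L^\infty L^2}<\infty$. So $e^{-it\Delta}u(t)$ converges in $L^2$. By (8.3) it is bounded in $H^{31/10}$, and therefore it converges in $H^3$. This proves Theorem 1(c). ∎

### Proof of Corollary 2

We may assume $s=2+\delta$ with $0<\delta<2/5$. Theorem 1 applies by Sobolev embedding. By Lemma 3(i) and interpolation, $\mathcal M$ acts on $H^\delta$. So (8.2) at $t=0$ gives $\|q(0)\|_{H^\delta}\lesssim\|u_0\|_{H^s}$. Since $\|q_k(t)\|_2\le2c_k$, the definition of $c_k$ gives $\|q(t)\|_{H^\delta}\lesssim_s\|u_0\|_{H^s}$ for all $t$.

Take $r=2/(1-\delta)>2$. By Sobolev embedding and (8.1),
$$\|G(t)-G_\infty\|_\infty\lesssim_s\|G(t)-G_\infty\|_2+\|q(t)\|_r\lesssim_s\|u_0\|_{H^s}.$$
The surface is therefore a graph at all times. The stated bounds follow from this inequality, (8.1) and Theorem 1(b). Scattering is Theorem 1(c). ∎
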